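\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notn}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\Tor}{\mathrm{Tor}}

\begin{document}

\title{Some Results On Syzygies Of Polytopes With Long Edges}
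\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 13D02; Secondary 14M25, 52B20}

\begin{abstract}
We study how the edge lengths of a lattice polytope control the syzygies of
its toric ring. Hering, Schenck and Smith proved that the $k$-th multiple of
a lattice $d$-polytope has Green's property $N_p$ when $k\ge d-1+p$. We prove
a theorem of the same shape with no divisibility hypothesis: over any field,
a lattice $d$-polytope whose edges all have lattice length at least $2d+p$
has property $N_p$. Equivalently, a line bundle on a projective toric
$d$-fold, singular or not, has property $N_p$ if its degree on every
invariant curve is at least $2d+p$. The bound is optimal up to a constant
factor. We also disprove a conjecture from 2007, according to which a simple
polytope is normal as soon as its edge lengths are at least the heights of
the Hilbert bases of its tangent cones.
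\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the minimal free resolution of the toric ring
$R_P=\bigoplus_{q\ge0}K[qP\cap\Z^d]$ of a lattice $d$-polytope $P$ over a
field $K$. One says that $P$ is normal, or has property $N_0$, if $R_P$ is
generated in degree one. It has property $N_1$ if in addition its toric ideal
is generated by quadrics, and property $N_p$ if moreover the first $p-1$
syzygy modules of these quadrics have only linear generators.

Theorems of Green \cite{Gr} and of Ein and Lazarsfeld \cite{EL} suggest that
the positivity needed for $N_p$ should be a term depending on the dimension,
plus one unit for each step of the resolution. For multiples of a polytope
this is confirmed by the following theorem, whose case $p=0$ goes back to
\cite{EW,BGT}.

\begin{theorem}\label{HSS}{\rm (Hering, Schenck and Smith \cite{HSS})}
Let $P$ be a lattice $d$-polytope, let $K$ have characteristic zero, and let
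$k\ge d-1+p$ be a positive integer. Then $kP$ has property $N_p$.
\end{theorem}

The proof factors a line bundle into $k$ globally generated ones. It
therefore does not apply to a polytope whose edges are long but have
unrelated lengths. Let $\ell(P)$ denote the least lattice length of an edge
of $P$. At an Oberwolfach workshop in 2007 it was conjectured that a simple
polytope is normal once $\ell(P)$ exceeds a bound depending only on $d$
\cite[p.~2310]{MFO}. Gubeladze \cite{Gu} proved this for all lattice
polytopes, with the bound $4d(d+1)$, and Haase and Hofmann \cite{HH} lowered
the bound to $2d(d+1)$. The syzygies of polygons are well understood
\cite{Sch}. For $d\ge3$ and $p\ge1$, however, we know of no published bound
on $\ell(P)$, depending only on $d$ and $p$, that guarantees $N_p$. This leads
to our first question.

\begin{question}\label{q1}
Does Theorem \ref{HSS} have a numerical form? That is, is there a constant
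$\alpha$ such that every lattice $d$-polytope with $\ell(P)\ge\alpha d+p$ has
property $N_p$?
\end{question}

The conjecture of \cite{MFO} has a second part, which would replace the
dimension by a measure of the singularities. It is stated in
\cite[Section 1]{Gu}, where it is left open. The \emph{height} on a tangent
cone of a simple polytope is the linear function that equals $1$ on the
primitive edge vectors.

\begin{question}\label{q2}
Let $P$ be a simple lattice polytope, and let $k$ be the largest height of a
Hilbert basis element of a tangent cone at a vertex of $P$. Does
$\ell(P)\ge k$ imply that $P$ is normal?
\end{question}

Our main result, Theorem \ref{main}, answers Question \ref{q1} affirmatively,
with $\alpha=2$ and in every characteristic. The answer to Question \ref{q2}
is no, by Example \ref{join}.

We start from an argument of Reid, Roberts and Vitulli
\cite[Proposition 3.1 and Lemma 3.5]{RRV} for monomial ideals. They write a
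point as a real combination of few generators, few enough that taking integer
parts splits off one generator, and then use induction. We apply this
rounding to edge vectors, as Gubeladze does in his parallelepiped covers
\cite{Gu}. If one rounds afresh at each step of the resolution, one pays for
the dimension $p+1$ times. To pay only once, we choose the edges and the
rounded point coherently over the whole polytope, so that neighboring choices
are joined by steps of a smallest size. The induction on $p$ then loses only
one such step each time.

In section 2 we fix a cone over $P$ and recall the Koszul and Ishida
complexes. Section 3 contains the rounding lemma and defines the coherent
choices just mentioned, which we call selections. In section 4 we construct a
selection that uses at most $2d$ edges at a time (Proposition
\ref{selection}). In section 5 we answer both questions, give applications,
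and discuss how far the bound could be improved.

\smallskip
\textbf{Conventions.} Throughout, $K$ is an arbitrary field,
$P\subset\R^d$ is a lattice polytope of dimension $d\ge1$, and
$\ell=\ell(P)$. Faces are nonempty, and a polytope is a face of itself. The
linear space parallel to a face $F$ is $\lin F$. Sums of sets are Minkowski
sums, and $\e_1,\e_2,\ldots$ are the standard basis vectors.

\section{Background}

We rescale $P$ so that its shortest edge has length one. Put
\[
Q=\{(x/\ell,1)\mid x\in P\}\subset\R^{d+1},\qquad C=\R_{\ge0}\,Q,\qquad
\A=\ell Q\cap\Z^{d+1}.
\]
Thus $\A$ is a copy of $P\cap\Z^d$. For a face $F$ of $Q$ let
$C_F=\R_{\ge0}F$. The \emph{degree} $\deg z$ of $z\in\R^{d+1}$ is its last
coordinate, so the points of $\A$ have degree $\ell$. We write $z\le z'$ if
$z'-z\in C$. For each edge $e=[v_e,w_e]$ of $Q$ we have
\[
w_e-v_e=\rho_eu_e,\qquad u_e\in\Z^{d+1}\text{ primitive},\qquad \rho_e\ge1 .
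\]
Moreover $\ell v_e$ and $\ell w_e$ belong to $\A$ and differ by an integer
multiple of $u_e$.

Let $T=K[C]$ be the algebra with basis $x^c$, where $c$ runs over all
\emph{real} points of $C$. It is graded by $\R^{d+1}$, and we call these
multidegrees \emph{weights}. Free modules over $T$ are understood to be
graded and finitely generated, and tensor products are taken over $T$. Let
$\KK$ be the Koszul complex over $T$ of the elements $x^a$, $a\in\A$. The
basis elements of $\KK_n$ have weights of degree $n\ell$.

\begin{definition}\label{Np}
Let $S$ be the standard graded polynomial ring with one variable for each
point of $\A$. Then $P$ has \emph{property $N_p$} if
$\Tor^S_n(R_P,K)_q=0$ for $0\le n\le p$ and $q\ge n+2$.
\end{definition}

This is the property described in the Introduction. The ring $R_P$ is the part
of $T$ with weights in $\Z^d\times\ell\Z$. Computing $\Tor$ by the Koszul
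complex gives
\begin{equation}\label{tor}
\Tor^S_n(R_P,K)_q=\bigoplus_{z\in\Z^d\times\{q\ell\}}H_n(\KK)_z .
\end{equation}

Orient the faces of $Q$, the vertices positively. The \emph{Ishida complex}
$\LL$ has the term $\bigoplus_{\dim F=j}K[C-C_F]$ in homological degree $-j$.
Its maps are the inclusions, multiplied by the incidence numbers $[F:F']$.
The diagonal inclusion is a map of complexes $T\to\LL$. The next lemma is
standard for lattice weights (see \cite[Section 6.3]{BH}). We include the
proof because our weights are real.

\begin{lemma}\label{ishida}
Let $\UU$ be a bounded complex of free $T$-modules whose basis elements have
weights of degree less than $\deg z$. Then $\UU_z\to(\UU\otimes\LL)_z$ is a
quasi-isomorphism.
\end{lemma}

\begin{proof}
It suffices to show that $T_w\to\LL_w$ is a quasi-isomorphism when
$\deg w>0$. We have $w\notin C-C_F$ exactly when $F$ lies in a facet of $Q$
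whose inequality is violated by the point $w/\deg w$. Hence $\LL_w$ is the
cellular cochain complex of $Q$ relative to the union of these facets. If
$w\in C$, the union is empty and the cohomology is $K=T_w$. If $w\notin C$,
the union is the part of the boundary of $Q$ visible from an outside point.
This is contractible, so the cohomology is $0=T_w$.
\end{proof}

We also need Minkowski's classical inequality for the centroid
\cite[\S34]{BF}.

\begin{lemma}\label{centroid}
Let $m_F$ be the centroid of a polytope $F$. If $s\ge\dim F$, then
$(s+1)m_F-F\subseteq sF$.
\end{lemma}

The usual statement is the case $s=\dim F$. The general case follows by
adding $(s-\dim F)m_F$.

\section{First Results on Rounding}

In this section we round real points to lattice points and compare the
different results of rounding. The comparison takes place in the following
graph.

\begin{definition}\label{graph}
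For $c\in C$ let $X(c)$ be the graph with vertex set
$\{a\in\A\mid a\le c\}$ in which $a$ and $a'$ are adjacent if there is a point
$b$ with
\[
a\le b,\qquad a'\le b,\qquad b\le c,\qquad \deg b=\ell+1 .
\]
\end{definition}

If $c\le c'$ then $X(c)$ is a subgraph of $X(c')$. The existence assertion in
the next lemma is the integer-part argument of \cite{RRV}. The connectedness
assertion is what we add to it.

\begin{lemma}\label{round}
Let $e_1,\ldots,e_k$ be edges of a face $F$ of $Q$, with repetitions allowed.
Suppose that $u_{e_1},\ldots,u_{e_k}$ span $\lin F$, and let $L$ be the
lattice they generate. Let $c\in C$, let $D\subseteq C$ be nonempty and
convex, and suppose that
\[
Z:=c-D-(e_1+\cdots+e_k)\subseteq\ell F .
\]
Then every coset $\gamma$ of $L$ in $\Z^{d+1}\cap\aff(\ell F)$ meets $Z$, and
$\gamma\cap Z$ lies in one connected component of $X(c)$.
\end{lemma}

\begin{proof}
Write $v_i,u_i,\rho_i$ for the data of $e_i$, and let
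$B=\prod_i[0,\rho_i]$. Define
\[
\pi:D\times\R^k\to\aff(\ell F),\qquad
\pi(r,s)=c-r-\sum_i(v_i+s_iu_i).
\]
Then $\pi$ is surjective and $Z=\pi(D\times B)$. The lattice points of $Z$ are
vertices of $X(c)$, since $Z\subseteq\ell Q$ and $c-Z\subseteq C$.

Fix $a\in\gamma$. For $(r,s)$ in the nonempty convex set $\pi^{-1}(a)$ put
\[
N(r,s)=\Bigl\{a-\sum_in_iu_i\ \Big|\ n\in\Z^k,\ s+n\in B\Bigr\}
\subseteq\gamma\cap Z .
\]
This set is nonempty, because $\rho_i\ge1$ allows the choice
$n_i=-\lfloor s_i\rfloor$. Every point of $\gamma\cap Z$ lies in some
$N(r,s)$. Indeed, if $\pi(r,s')=a-\sum n_iu_i$ with $s'\in B$, then
$(r,s'-n)\in\pi^{-1}(a)$.

We claim that $N(r,s)$ lies in one component of $X(c)$. The admissible
vectors $n$ are the integer points of a box, so it suffices to compare two of
them that differ in one coordinate $j$. The two points of $N(r,s)$ then have
the form $b-p$ and $b-p'$ with $p,p'\in e_j$, where
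\[
b=c-r-\sum_{i\ne j}\bigl(v_i+(s_i+n_i)u_i\bigr).
\]
Here $b\le c$ and $\deg b=\ell+1$, so the two points are adjacent.

Finally, $B$ is compact, so $N(r',s')\subseteq N(r,s)$ when $(r',s')$ is close
to $(r,s)$. Thus the component containing $N(r,s)$ is locally constant on
$\pi^{-1}(a)$, and hence constant.
\end{proof}

No single set of edges serves for the whole polytope. The following
definition says what we require when the edges vary.

\begin{definition}\label{defsel}
A \emph{selection of excess $m$} consists of a continuous map $c:Q\to C$ and
nonempty sets $\Sigma(y)\subseteq\A$, for $y\in Q$, such that
\begin{enumerate}
\item[(A)] $c(F)\subseteq C_F$ for every face $F$, and $\deg c(y)\le\ell+m$
for every $y$;
\item[(B)] $\Sigma(y)$ lies in one component of $X(c(y))$;
\item[(C)] $\Sigma(y')\subseteq\Sigma(y)$ for all $y'$ sufficiently close to
$y$.
\end{enumerate}
\end{definition}

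We will use selections in the following discrete form.

\begin{lemma}\label{labels}
Suppose that a selection of excess $m$ exists, and let $\epsilon>0$. Then
there are a triangulation $\T$ of $Q$, a point $c_\sigma\in C$ for each
simplex $\sigma$ of $\T$, and a point $a_y\in\A$ for each vertex $y$ of $\T$,
with the following properties.
\begin{enumerate}
\item[{\rm(a)}] $\deg c_\sigma<\ell+m+\epsilon$, and $c_\sigma\in C_F$ whenever
$\sigma$ lies in the face $F$.
\item[{\rm(b)}] $c_\tau\le c_\sigma$ whenever $\tau\subseteq\sigma$.
\item[{\rm(c)}] $a_y\le c_y$. If $\sigma=[y,y']$ is an edge of $\T$, then $a_y$
and $a_{y'}$ lie in the same component of $X(c_\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s_F$ be the sum of the vertices of $F$. It lies in the relative interior
of $C_F$, and $s_{F'}\le s_F$ for $F'\subseteq F$. Fix $\kappa>0$ with
$(d+1)\kappa\deg s_Q<\epsilon$. By (A) and uniform continuity we can choose
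$\T$ so fine that $c(y)\le c(y')+\kappa s_F$ whenever $y$ and $y'$ lie in a
common simplex contained in $F$. Put
\[
c_\sigma=c(y_\sigma)+(\dim\sigma+1)\,\kappa\,s_{F_\sigma},
\]
where $y_\sigma$ is the barycenter of $\sigma$ and $F_\sigma$ is the smallest
face of $Q$ containing $\sigma$. Then (a) and (b) hold, and
$c(y)\le c_\sigma$ for all $y\in\sigma$.

Choose $a_y\in\Sigma(y)$. For $y\in\sigma$ the set $\Sigma(y)$ lies in one
component of $X(c_\sigma)$, by (B). By (C) this component is locally constant
in $y$, so it is constant on $\sigma$. This proves (c).
\end{proof}

\section{Selections of Excess $2d$}

\textbf{Conventions.} We use the barycentric subdivision of $Q$ whose vertices
are the centroids $m_F$. Each $y\in Q$ is uniquely a convex combination
$y=\sum_Ft_F(y)\,m_F$ in which the faces with $t_F(y)>0$ form a chain. We call
this chain the \emph{support} of $y$. The functions $t_F$ are continuous. If
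$y$ lies in a face $F$, then its support consists of faces of $F$.

We choose the edges to be used at $y$ by the greedy algorithm for a basis of
least cost, keeping all the edges that tie.

\begin{notn}\label{cheap}
Let $\theta=1/(d+2)$. A support has at most $d+1$ members, so some $t_F(y)$
exceeds $\theta$. Let
\[
G(y)\subseteq H(y)\subseteq A(y)
\]
be the smallest faces $F$ with $t_F(y)>0$, with $t_F(y)\ge\theta$, and with
$t_F(y)>\theta$, respectively.

Choose numbers $\delta_e\in(0,\theta)$, one for each edge of $Q$, that
together with $1$ are linearly independent over $\Q$. For a vertex $v$ and an
edge $e$ of $Q$ set
\[
\eta_y(v)=\sum_{F\not\ni v}t_F(y),\qquad
\omega_y(e)=\eta_y(v_e)+\eta_y(w_e)+\delta_e .
\]
We call $\omega_y(e)$ the \emph{cost} of $e$. An edge $e$ is \emph{cheap} at
$y$ if $u_e$ is not in the span of the vectors $u_f$ with
$\omega_y(f)<\omega_y(e)$. Let $E(y)$ be the set of cheap edges contained in
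$A(y)$.
\end{notn}

\begin{lemma}\label{greedy}
For every $y\in Q$ the following hold.
\begin{enumerate}
\item[{\rm(a)}] The vectors $u_e$, $e\in E(y)$, span $\lin A(y)$.
\item[{\rm(b)}] Every edge in $E(y)$ meets $H(y)$.
\item[{\rm(c)}] $|E(y)|\le2d-\dim G(y)$.
\item[{\rm(d)}] For all $y'$ in a neighborhood of $y$ we have
\[
G(y')\subseteq G(y),\qquad H(y)\subseteq A(y')\subseteq A(y),\qquad
E(y')\subseteq E(y),
\]
and every face containing $y'$ contains $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $F$ in the support of $y$ put $s(F)=\sum_{F'\subsetneq F}t_{F'}(y)$. Then
$\eta_y\le s(F)$ at the vertices of $F$, and $\eta_y\ge s(F)+t_F(y)$ at all
other vertices. Fix a vertex $v_0$ of $G(y)$, so that $\eta_y(v_0)=0$. We see
that
\begin{equation}\label{star}
\begin{gathered}
\text{the edges of $F$ at $v_0$ span $\lin F$,}\\
\text{and each of them costs less than $s(F)+\theta$.}
\end{gathered}
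\end{equation}

(a) Let $A=A(y)$. An edge not contained in $A$ has an endpoint outside $A$, so
it costs more than $s(A)+\theta$. Hence the edges that cost less than
$s(A)+\theta$ all lie in $A$, and by \eqref{star} they span $\lin A$. By
induction on the cost, the cheap ones among them span the same space.

(b) Suppose that an edge $e$ of $A(y)$ misses $H(y)$. Let $F$ be the smallest
face in the support that contains $e$. One endpoint of $e$ lies outside all
the smaller faces in the support, so $\eta_y$ equals $s(F)$ there. The other
endpoint lies outside $H(y)$, so $\eta_y\ge\theta$ there. Thus
$\omega_y(e)>s(F)+\theta$, and \eqref{star} shows that $e$ is not cheap.

(c) For each value of the cost on $E(y)$, mark one edge of $E(y)$ with that
cost. The marked edges have linearly independent directions, so there are at
most $d$ of them. Each unmarked $e\in E(y)$ has the same cost as a marked edge
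$e^*$. Therefore $\delta_e-\delta_{e^*}$ lies in the $\Q$-span $W$ of the
numbers $t_F(y)$. These differences, together with $1\in W$, are linearly
independent over $\Q$. The support has at most $d-\dim G(y)+1$ members, and
this bounds $\dim_\Q W$. So at most $d-\dim G(y)$ edges are unmarked.

(d) Strict inequalities between continuous functions persist near $y$. So for
$y'$ near $y$ we have $t_{G(y)}(y')>0$ and $t_{A(y)}(y')>\theta$, while
$t_F(y')>\theta$ forces $t_F(y)\ge\theta$. This gives the inclusions of faces.
For the same reason, an edge that is not cheap at $y$ is not cheap at $y'$.
Hence $E(y')\subseteq E(y)$. The last assertion holds because faces are
closed.
\end{proof}

The edges in $E(y)$ need not generate the whole lattice of $A(y)$, so we must
also choose a coset. We take the one determined by the vertices of $G(y)$. To
make this choice unambiguous we need access to every edge of $G(y)$. Lemma
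\ref{centroid} provides it, and the term $\dim G(y)$ in Lemma \ref{greedy}(c)
leaves room for it.

\begin{prop}\label{selection}
If $\ell\ge2d$, then there is a selection of excess $2d$.
\end{prop}

\begin{proof}
Cover $Q$ by finitely many open neighborhoods as in Lemma \ref{greedy}(d),
belonging to points $y_i$. Let $(\psi_i)$ be a subordinate partition of unity.
Write $G_i=G(y_i)$, $E_i=E(y_i)$ and $\varepsilon_i=\min(1,\dim G_i)$. By
Lemma \ref{greedy}(c),
\begin{equation}\label{budget}
\ell-|E_i|\ge\dim G_i\qquad\text{and}\qquad |E_i|+\varepsilon_i\le2d .
\end{equation}
Define
\[
c_i=(\ell-|E_i|+\varepsilon_i)\,m_{G_i}+\sum_{e\in E_i}(v_e+w_e),
\qquad c(y)=\sum_i\psi_i(y)\,c_i .
\]
Then $\deg c_i=\ell+|E_i|+\varepsilon_i\le\ell+2d$. If $y\in F$ and
$\psi_i(y)>0$, then $y_i\in F$. In that case $A(y_i)\subseteq F$ and so
$c_i\in C_F$. This proves condition (A).

Fix $y$. From now on, sums over $i$ run over the indices with $\psi_i(y)>0$.
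For these indices, parts (b) and (d) of Lemma \ref{greedy} give
\begin{equation}\label{near}
G(y)\subseteq G_i\subseteq A(y),\qquad E(y)\subseteq E_i,\qquad
e\cap A(y)\neq\emptyset\ \text{ for }e\in E_i .
\end{equation}
For $e\in E_i$ put $e^y=v_e+w_e-(e\cap A(y))$. This is $e$ itself if
$e\subseteq A(y)$, and otherwise it is the endpoint of $e$ outside $A(y)$. Let
\[
Z(y)=c(y)-\sum_i\psi_i(y)\Bigl(\varepsilon_iG_i+\sum_{e\in E_i}e^y\Bigr).
\]
By \eqref{budget}, \eqref{near} and Lemma \ref{centroid},
\[
c_i-\varepsilon_iG_i-\sum_{e\in E_i}e^y\ \subseteq\
(\ell-|E_i|)\,G_i+\sum_{e\in E_i}(e\cap A(y))\ \subseteq\ \ell A(y).
\]
Hence $Z(y)\subseteq\ell A(y)$.

Let $L_0$ be the lattice generated by the $u_e$ with $e\in E(y)$. Let $L(y)$
be generated by $L_0$ and the $u_f$, where $f$ runs over the edges of $G(y)$.
Put
\[
\Gamma(y)=\ell v+L(y),\qquad \Sigma(y)=\Gamma(y)\cap Z(y),
\]
where $v$ is a vertex of $G(y)$. The coset $\Gamma(y)$ does not depend on $v$,
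because the graph of $G(y)$ is connected. It is contained in
$\Z^{d+1}\cap\aff(\ell A(y))$.

Next we check condition (B). Set
\[
D_0=\sum_i\psi_i(y)\sum_{e\in E_i\setminus E(y)}e^y,\qquad
D=D_0+\sum_i\psi_i(y)\,\varepsilon_iG_i .
\]
These are nonempty convex subsets of $C$, and
$Z(y)=c(y)-D-\sum_{e\in E(y)}e$. By Lemma \ref{greedy}(a) and Lemma
\ref{round}, each coset $\gamma$ of $L_0$ in $\Gamma(y)$ meets $Z(y)$, and
$\gamma\cap Z(y)$ lies in one component $[\gamma]$ of $X(c(y))$. In particular
$\Sigma(y)$ is nonempty.

Let $f$ be an edge of $G(y)$. By \eqref{near}, every $G_i$ contains $f$, and
every $\varepsilon_i$ equals $1$. Hence $D_0+f\subseteq D$, and
\[
Z':=c(y)-D_0-f-\sum_{e\in E(y)}e\ \subseteq\ Z(y).
\]
We apply Lemma \ref{round} to $Z'$ in two ways. With the convex set $D_0+f$
and the edges of $E(y)$, it shows that $Z'$ meets both $\gamma$ and
$\gamma+u_f$. With the convex set $D_0$ and the edges of $E(y)$ followed by
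$f$, it shows that $(\gamma+\Z u_f)\cap Z'$ lies in one component. Therefore
$[\gamma]=[\gamma+u_f]$. The vectors $u_f$ generate $L(y)/L_0$, so all the
components $[\gamma]$ coincide. This proves (B).

Finally let $y'$ tend to $y$. By Lemma \ref{greedy}(d) we have
$L(y')\subseteq L(y)$, and a vertex of $G(y')$ is also a vertex of $G(y)$. So
$\Gamma(y')\subseteq\Gamma(y)$. Since $A(y')\subseteq A(y)$, we have
$e^{y'}\subseteq e^y$ for $e\in E_i$ whenever $\psi_i(y)>0$. The terms of
$Z(y')$ with $\psi_i(y)=0$ tend to zero. Thus $Z(y')$ eventually lies in any
given neighborhood of the compact set $Z(y)$. As $\A$ is finite, eventually
$Z(y')\cap\A\subseteq Z(y)$. This proves (C).
\end{proof}

\section{Edge Lengths and Property $N_p$}

We are now ready for the main theorem.

\begin{theorem}\label{main}
Let $P$ be a lattice $d$-polytope with $\ell=\ell(P)\ge2d$, and let $K$ be any
field. Then
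\[
\Tor^S_n(R_P,K)_q=0\qquad\text{whenever}\quad(q-n-1)\,\ell\ge2d+n .
\]
In particular, if every edge of $P$ has lattice length at least $2d+p$, then
$P$ has property $N_p$.
\end{theorem}

We first settle Question \ref{q2}. The example shows that the dimension term
in Theorem \ref{main} cannot be replaced by any function of the heights of the
Hilbert bases, even for simplices. It rests on the fact that normality is not
monotone under dilation, which is known from \cite{CHHH,LM}.

\begin{example}\label{join}
Let $r\ge3$ be odd. Divide the coordinates of $\R^{4r}$ into $r$ blocks of
four, with indicator vectors $z_1,\ldots,z_r$. Let
\[
\Lambda=2\Z^{4r}+\Z z_1+\cdots+\Z z_r,\qquad
P=\Bigl\{x\in\R^{4r}_{\ge0}\ \Big|\ \sum x_i=2r\Bigr\}.
\]
With respect to $\Lambda$, the polytope $P$ is a lattice simplex of dimension
$4r-1$. Its vertices are $2r\e_i$ and its primitive edge vectors are
$2(\e_j-\e_i)$, so every edge has length $r$.

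By symmetry it is enough to consider the tangent cone at $2r\e_1$. Its lattice
points are the $x\in\Lambda$ with $\sum x_i=0$ and $x_i\ge0$ for $i\ne1$. The
height of such a point is $\frac12\sum_{i\ne1}x_i$. Subtract $z_j-4\e_1$ from
$x$ for each block $j$ on which $x$ is odd. What remains is a sum of primitive
edge vectors. So the Hilbert basis consists of edge vectors and vectors
$z_j-4\e_1$, and all its heights are at most $2<r$. These vectors lie in
$P-2r\e_1$. Hence $P$ is very ample and its lattice points generate the
lattice, so that our notion of normality agrees with that of \cite{Gu}.

The point $(1,\ldots,1)$ lies in $2P\cap\Lambda$. If it were the sum of two
lattice points of $P$, each summand would be a $0/1$ vector in $\Lambda$. Such
a vector is a union of blocks, so its coordinate sum is divisible by $4$. But
$2r$ is not divisible by $4$. Thus $P$ is not normal.
\end{example}

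The proof of Theorem \ref{main} follows the pattern of Mumford's lemma on
regularity, which also underlies \cite{Gr,HSS}. There one uses the Koszul
complex of a factor of the line bundle. We have no such factor, and we use
instead a labeled cell complex in the sense of Bayer and Sturmfels \cite{BS}.

Let $\T$ and $c_\sigma$ be as in Lemma \ref{labels}, and orient the simplices
of $\T$. Let $\FF$ be the complex of free $T$-modules with one basis element
$[\sigma]$ of weight $c_\sigma$ in homological degree $\dim\sigma$ for each
simplex $\sigma$, and with
\[
\partial[\sigma]=\sum_\tau[\sigma:\tau]\,x^{c_\sigma-c_\tau}[\tau].
\]
Sending $[y]$ to $x^{c_y}$ for each vertex $y$ defines a map of complexes
$\FF\to T$. The complex $\FF$ need not be acyclic, but the following property
will suffice.

\begin{prop}\label{split}
Let $\UU$ be a bounded complex of free $T$-modules. Suppose that the basis
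elements of $\UU\otimes\FF$ have weights of degree less than $\deg z$. Then
$H_n(\UU\otimes\FF)_z\to H_n(\UU)_z$ is surjective for all $n$.
\end{prop}

\begin{proof}
For a face $F$ of $Q$ put
\[
\zeta_F=\sum_{\sigma\subseteq F,\ \dim\sigma=\dim F}\pm\,x^{-c_\sigma}[\sigma]
\ \in\ K[C-C_F]\otimes\FF_{\dim F},
\]
with signs comparing the orientations of $\sigma$ and $F$. This makes sense by
Lemma \ref{labels}(a), and $\zeta_F$ has weight zero. It is the fundamental
chain of $F$, so $\partial\zeta_F=\sum_{F'}[F:F']\,\zeta_{F'}$. Hence, for
suitable signs depending on $\dim F$ and positive on the vertices,
$\zeta=\sum_F\pm\zeta_F$ is a cycle of homological degree zero in
$\FF\otimes\LL$. Its image in $\LL$ is the image of $1\in T$.

Let $\xi$ be a cycle of $\UU_z$. Then $\xi\otimes\zeta$ is a cycle of
$(\UU\otimes\FF\otimes\LL)_z$ that maps to $\xi\otimes1$ in
$(\UU\otimes\LL)_z$. By Lemma \ref{ishida}, applied to $\UU\otimes\FF$ and to
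$\UU$, tensoring with $\LL$ changes neither homology group. So the class of
$\xi$ is in the image.
\end{proof}

\begin{prop}\label{vanish}
Suppose that there is a selection of excess $m\le\ell$. Then for all $n\ge0$,
\[
H_n(\KK)_z=0\qquad\text{whenever}\quad\deg z\ge(n+1)\ell+m+n .
\]
\end{prop}

\begin{proof}
We use induction on $n$. The complex $\KK_z$ depends only on which of
finitely many points $z-a_1-\cdots-a_j$ lie in the closed cone $C$. It is
therefore unchanged when we add a sufficiently small element of $C$ to $z$. So
we may assume that $\deg z>(n+1)\ell+m+n$. By Lemma \ref{labels} we can then
choose $\T$ so that
\begin{equation}\label{room}
\deg(z-c_\sigma)>n\ell+n\qquad\text{for all }\sigma .
\end{equation}

We now replace the first two terms of $\FF$. Let $\MM_0=\KK_1$, with basis
$[a]$ of weight $a$ for $a\in\A$, and map it to $T$ by $[a]\mapsto x^a$. Define
$\phi_0:\FF_0\to\MM_0$ by $\phi_0[y]=x^{c_y-a_y}[a_y]$. For each edge
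$\sigma=[y,y']$ of $\T$, Lemma \ref{labels}(c) gives a path from $a_y$ to
$a_{y'}$ in $X(c_\sigma)$. For each step $a,a'$ of this path choose
$b\le c_\sigma$ as in Definition \ref{graph}. Let $\MM_1$ be free on the
resulting triples $[a,a',b]$, of weight $b$, with
\[
\partial[a,a',b]=x^{b-a'}[a']-x^{b-a}[a].
\]
Let $\phi_1[\sigma]$ be the sum of the elements $x^{c_\sigma-b}[a,a',b]$ along
the path. The boundary of this sum telescopes, so
$\partial\phi_1=\phi_0\partial$. We obtain a complex
\[
\MM:\quad\cdots\longrightarrow\FF_3\longrightarrow\FF_2
\xrightarrow{\ \phi_1\partial\ }\MM_1\longrightarrow\MM_0 ,
\]
and the map $\FF\to T$ factors as $\FF\to\MM\to T$. The point of the
construction is that the weights of the basis of $\MM_1$ have degree only
$\ell+1$.

Let $\UU$ be the truncation $\KK_n\to\cdots\to\KK_0$. Then $H_n(\UU)$ is the
module of cycles in $\KK_n$, and $H_i(\UU)=H_i(\KK)$ for $i<n$. By
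\eqref{room}, Proposition \ref{split} applies to $\UU$. It follows that
\begin{equation}\label{onto}
H_n(\UU\otimes\MM)_z\to H_n(\UU)_z\quad\text{is surjective.}
\end{equation}

Let $j\ge1$, and let $w$ be the weight of a basis element of $\MM_j$. We claim
that $H_{n-j}(\UU)_{z-w}=0$. This is trivial for $j>n$. If $j=1\le n$, then
\[
\deg(z-w)\ge n\ell+m+n-1 .
\]
If $2\le j\le n$, then \eqref{room} and $m\le\ell$ give
\[
\deg(z-w)>n\ell+n\ge(n-j+1)\ell+m+(n-j).
\]
In both cases the claim is the induction hypothesis for $n-j$.

Filter $\UU\otimes\MM$ by the subcomplexes $\UU\otimes\MM_{\le j}$. By the
claim, the $j$-th quotient has no $n$-th homology in weight $z$ for $j\ge1$.
Hence $H_n(\UU\otimes\MM_0)_z\to H_n(\UU\otimes\MM)_z$ is surjective. Together
with \eqref{onto}, this says that every cycle $\xi\in\KK_n$ of weight $z$ has
the form $\sum_{a\in\A}x^a\xi_a$ with cycles $\xi_a\in\KK_n$. Then $\xi$ is the
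boundary of $\sum_a[a]\wedge\xi_a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{selection} we may take $m=2d$ in Proposition
\ref{vanish}. The first assertion now follows from \eqref{tor}. If
$\ell\ge2d+p$, $n\le p$ and $q\ge n+2$, then $(q-n-1)\ell\ge\ell\ge2d+n$. This
gives the second assertion.
\end{proof}

In geometric terms the theorem reads as follows. As usual, toric varieties
are normal.

\begin{cor}\label{geom}
Let $\mathcal L$ be a line bundle on a projective toric variety $Y$ of
dimension $d$.
\begin{enumerate}
\item[{\rm(a)}] If $\mathcal L\cdot\gamma\ge2d+p$ for every invariant curve
$\gamma$, then $\mathcal L$ has property $N_p$.
\item[{\rm(b)}] If $Y$ is Gorenstein and $\mathcal L\cdot\gamma\ge3d+1+p$ for
every invariant curve $\gamma$, then $\omega_Y\otimes\mathcal L$ has property
$N_p$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) The bundle $\mathcal L$ is ample, and the numbers $\mathcal L\cdot\gamma$
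are the edge lengths of its polytope.

(b) Let $\ell$ be the least of these numbers. By Fujino's cone theorem
\cite[Theorem 0.1]{Fu}, each extremal ray of the cone of curves of $Y$
contains an invariant curve $\gamma$ with $-K_Y\cdot\gamma\le d+1$. Hence
$K_Y+\frac{d+1}{\ell}\mathcal L$ is nef. For every invariant curve $\gamma$ we
get
\[
(K_Y+\mathcal L)\cdot\gamma\ \ge\
\Bigl(1-\frac{d+1}{\ell}\Bigr)\mathcal L\cdot\gamma\ \ge\ \ell-d-1\ \ge\ 2d+p ,
\]
and (a) applies.
\end{proof}

\begin{example}
Let $d\ge2$, and consider the simplex
$\conv(0,\lambda_1\e_1,\ldots,\lambda_d\e_d)$, whose toric ring is discussed in
\cite{RRV}. Its edge lengths are the $\lambda_i$ and the
$\gcd(\lambda_i,\lambda_j)$. So it has property $N_p$ when all the pairwise
greatest common divisors are at least $2d+p$. For instance, take $d\ge3$,
choose pairwise coprime integers $q_{\{i,j\}}\ge2d+p$, and put
$\lambda_i=\prod_{j\ne i}q_{\{i,j\}}$. This simplex is not a proper multiple
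of any lattice polytope, so Theorem \ref{HSS} does not apply to it.
\end{example}

Two known families show that the order of growth in Theorem \ref{main} is
correct.

\begin{example}\label{lower}
Let $d\ge3$ and $\Delta=\conv(0,\e_1,\ldots,\e_{d-1},(1,\ldots,1,d))$; compare
\cite{EW}. A lattice point of $k\Delta$ with last coordinate $1$ has all its
coordinates at least $1$, which forces $k\ge d-2+2/d$. So $(d-2)\Delta$
contains no such point, while $2(d-2)\Delta$ contains $(1,\ldots,1)$. Hence
$(d-2)\Delta$ is not normal.

Next, Ottaviani and Paoletti \cite{OP} proved in characteristic zero that for
$d\ge2$ and $k\ge3$ the $k$-th multiple of the unimodular $d$-simplex fails
$N_{3k-2}$. Thus for $d\ge3$ the least bound on $\ell(P)$ that guarantees
$N_p$ over every field lies between $\max(d-1,\,p/3)$ and $2d+p$.
\end{example}

\begin{remark}
We have not reached the exact bound $d-1+p$ of Theorem \ref{HSS}, and we do not
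know whether it holds for $\ell(P)$ for all $p$. The second summand $d$ in our
bound comes from the ties counted in Lemma \ref{greedy}(c). By Proposition
\ref{vanish}, a selection of excess $d$ would give $N_p$ for
$\ell(P)\ge d+p$. A smaller excess is impossible in general. Indeed, when $P$
is a multiple of the unimodular simplex, there are points $z\in C$ of degree
arbitrarily close to $\ell+d$ that lie above no point of $\A$.
\end{remark}

\end{document}
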